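\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\range}{range}
\newcommand{\gap}{\mathrm{gap}}

\begin{document}
\title{The sharp rank threshold for solving bisection and max-cut SDPs of almost every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
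The Burer--Monteiro method replaces the $n\times n$ variable of a semidefinite program by a factor with $r$ columns. Its general guarantees need $r\approx\sqrt{2n}$ and exclude a null set of cost matrices, so they say nothing about unweighted graphs. We determine the correct value of $r$ for almost every unweighted graph. Let $r_*=\frac52(4n/15\pi)^{2/5}\approx0.932\,n^{2/5}$. For both the minimum bisection SDP and the max-cut SDP, every optimal solution has rank $(1+o(1))r_*$, and every second order stationary point of the factorized problem is exactly optimal once $r\ge(1+\eps)r_*$. We also find the optimal solution to leading order and the first correction to the spectral bound on the optimal value. The rank and value results extend to equipartition into at most $n^{1/5}$ parts. The earlier bounds on the optimal max-cut rank of a random graph were $n^{1/7-o(1)}$ from below and $\sqrt{2n}$ from above. Our main tool is a comparison theorem, which transfers exponentially likely properties of a uniformly random subspace to all low-energy configurations of a random sign matrix.
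\end{abstract}

\noindent{\bf keywords:} Minimum bisection, max-cut, graph equipartition, Burer--Monteiro method, low rank SDP, random graph

\section{Introduction}
\subsection{Literature Review}
Let $L$ be the Laplacian of a graph on $n$ vertices and let $e$ be the all ones vector. The semidefinite relaxations of minimum bisection and max-cut are
\begin{align}
{\rm BIS:}\quad&\min\{\ip LX:\ \diag(X)=e,\ Xe=0,\ X\succeq0\},\label{BIS}\\
{\rm CUT:}\quad&\max\{\ip LX:\ \diag(X)=e,\ X\succeq0\}.\label{CUT}
\end{align}
Adding $X\preceq\frac n{k-1}I$ to \eqref{BIS} gives the relaxation of equipartition into $k$ parts. Large instances are solved by the method of Burer and Monteiro \cite{BM}, which substitutes $X=RR^\top$ with $R\in\R^{n\times r}$ and runs a local algorithm on $R$. Memory and work grow with $r$. The basic question is how small $r$ can be if every second order stationary point is to solve the SDP.

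An optimal solution of rank at most about $\sqrt{2n}$ always exists \cite{Bar,Pat}. Boumal, Voroninski and Bandeira \cite{BVB} proved that this many columns suffice on a smooth feasible set, for all costs outside a set of measure zero. Tang and Toh \cite{TT} extended that result to regular points of the equipartition problem, with $r$ about $k+\sqrt{2n}$, and described the singular points of the factorized feasible set. These results cannot be much improved as statements about arbitrary costs. For \eqref{CUT}, spurious points occur on a set of costs of positive measure slightly below $\sqrt{2n}$ \cite{WW}, and for special costs up to $r=n/2$ \cite{OSV}.

Two gaps separate this theory from computation. First, unweighted graphs form a finite set of costs, so all of them could be exceptional. Smoothed analysis \cite{CM} also needs continuous noise. Second, the ranks used successfully in practice are well below $\sqrt{2n}$, as in the rank adaptive experiments of \cite{TT}. Small ranks are known to suffice when a strong planted signal makes the solution rank one \cite{BBV,EW}. Without a signal, Mei et al.\ \cite{MMMO} showed that second order stationary points are optimal up to a relative error $O(1/r)$.

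For Gaussian weights, \eqref{CUT} is the ground state problem of a spin glass with infinitely many spin components. Hastings \cite{Has} and Aspelmeier and Moore \cite{AM} predicted by physical arguments that its rank is of order $n^{2/5}$. Montanari and Sen \cite{MS} found the leading term of the optimal value for Gaussian weights and for random graphs of large degree. The closest work to ours is by Bhardwaj and Narayanan \cite{BN}. They proved that the optimal rank of \eqref{CUT} for a uniformly random graph is at least $c(n/\log^3n)^{1/7}$, and they left the true growth rate as a conjecture.

\subsection{Our Contribution}
Let the graph be uniformly random, that is, drawn from $G(n,\frac12)$, with adjacency entries $a_{ij}$. For $i\ne j$ put $W_{ij}=(2a_{ij}-1)/\sqrt n$ in the case of \eqref{BIS}, and $W_{ij}=(1-2a_{ij})/\sqrt n$ in the case of \eqref{CUT}. Fill the diagonal of $W$ with independent uniform values $\pm1/\sqrt n$. Define
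\[
H=2I-W,\qquad \mu=\Big(\frac{15\pi}{4n}\Big)^{2/5},\qquad r_*=\frac5{2\mu},\qquad \rho_*=(\mu I-H)_+,
\]
where $(\cdot)_+$ is the positive part of a symmetric matrix.

\begin{theo}\label{main}
Fix $\eps\in(0,1)$ and consider either \eqref{BIS} or \eqref{CUT}. With probability tending to one as $n\to\infty$, the following statements hold.
\begin{itemize}
\item[(i)] Every optimal solution $X$ satisfies $|\rank(X)-r_*|<\eps r_*$. In particular, no factor with $r\le(1-\eps)r_*$ columns solves the SDP.
\item[(ii)] For every $r\ge(1+\eps)r_*$ and every second order stationary point $R\in\R^{n\times r}$ of the factorized problem, $RR^\top$ is an optimal solution of the SDP.
\item[(iii)] Every optimal solution satisfies $\|X-n\rho_*\|_F\le\eps\|n\rho_*\|_F$. The optimal value is
\[
\Tr(L)\mp\Big(n^{3/2}-\big(\tfrac5{14}(15\pi/4)^{2/5}+o(1)\big)n^{11/10}\Big),
\]
with the upper sign for \eqref{BIS}.
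\end{itemize}
\end{theo}

\begin{coro}\label{equi}
With probability tending to one, for all $2\le k\le n^{1/5}$, the equipartition SDP has the same optimal solutions as \eqref{BIS}. It can therefore be solved by dropping the spectral constraint and finding any second order stationary point with $r\ge(1+\eps)r_*$.
\end{coro}

A graph has neither a density nor rotational invariance, so dimension counting and Gaussian computations are not directly available. The proof has three ingredients.
\begin{itemize}
\item We prove a comparison theorem (Theorem~\ref{compare}). After Gaussian noise is added, every configuration of low energy for $H$ avoids any given exponentially small set of subspaces. The theorem uses a Lindeberg interpolation, as do \cite{CH,MS,BN}. In \cite{MS,BN} the free energy approximates a maximum, which forces a very low temperature and a large error. We work at constant temperature and recover individual configurations by shifting a Gaussian measure.
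\item We show that the $n$ diagonal constraints act on $\rho=X/n$ like the penalty $\frac12\|\rho\|_F^2$. Minimizing $\ip H\rho+\frac12\|\rho\|_F^2$ over $\rho\succeq0$ of unit trace gives $\rho_*$ asymptotically, which explains the constants.
\item We pass from approximate to exact statements by counting the small eigenvalues of the dual slack matrix.
\end{itemize}

\subsection{Organization of this Paper}
Section~\ref{s2} proves the comparison theorem. Section~\ref{s3} locates the optimal solution, and Section~\ref{s4} studies the dual slack matrix. Section~\ref{s5} treats second order stationary points and completes the proof of Theorem~\ref{main}. Section~\ref{s6} concludes. The appendices contain three auxiliary lemmas and the construction of a nearly optimal feasible point.

\subsection{Notation}
\begin{itemize}
\item[(1)] $J=I-ee^\top/n$, $p=n^{2/5}$, $\delta=1/p$ and $\nu_*=5\mu/7$.
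\item[(2)] $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the spectral, Frobenius and nuclear norms, and $|X|_4=(\sum_{i,j}X_{ij}^4)^{1/4}$. The Euclidean norm is $\|\cdot\|$. Row $i$ of $R$, viewed as a column vector, is $R_i$. The entrywise product is $\circ$.
\item[(3)] $h_1\le\dots\le h_n$ are the eigenvalues of $H$. We put $H_\kappa=H+\kappa I$, $G_\kappa=H_\kappa^{-1}$ and $G=G_\delta$. The \emph{energy} of a matrix $Y$ with $n$ rows is $\En(Y)=\Tr(Y^\top H_\delta Y)/n$.
\item[(4)] ``Whp'' means with probability tending to one. Constants in $\lesssim$ and $O(\cdot)$ may depend on fixed parameters unless we say otherwise. All error terms are uniform over the matrices quantified in a statement.
\item[(5)] For scalars, $x\prec y$ means that for all fixed $c,c'>0$ we have $|x|\le n^cy$ outside an event of probability $O(n^{-c'})$.
\end{itemize}

\subsection{Preliminaries}
We treat the two problems together. Let $\V=e^\perp$ for \eqref{BIS} and $\V=\R^n$ for \eqref{CUT}, and let $\Pi$ be the orthogonal projector onto $\V$. Put $C=H+ee^\top/\sqrt n$ and $\nu(X)=\ip CX/n$. For feasible $X$,
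\begin{equation}\label{value}
\ip LX=\Tr(L)\mp n^{3/2}\big(1-\nu(X)/2\big)+O(n),
\end{equation}
and the last term does not depend on $X$. So both problems minimize $\nu$. We write $\bar\nu$ for the minimum.

Let $R$ be feasible, $X=RR^\top$ and $\rho=X/n$. The factorized feasible set is smooth except at the rank one points of \eqref{BIS} \cite[Proposition 3.1]{TT}. A smooth point $R$ is \emph{second order stationary} if there is $\lambda\in\R^n$ such that, with $\Lambda=\Diag(\lambda)$ and $S=\Pi(C+\Lambda)\Pi$,
\begin{equation}\label{sosp}
SR=0,\qquad \ip S{VV^\top}\ge0\ \text{ whenever }\ \Pi V=V,\ \diag(VR^\top)=0.
\end{equation}
A singular point is called second order stationary if it has no escaping direction in the sense of \cite[Definition B.2]{TT}. For $r\ge3$ such a point solves \eqref{BIS}, by \cite[Theorem B.3]{TT} and the rank bound following it. Hence only \eqref{sosp} needs to be considered.

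Slater's condition holds on $\V$. We fix an optimal multiplier $\bar\lambda$. Its slack matrix $\bar S\succeq0$ satisfies $\bar S\bar X=0$ for every optimal $\bar X$.

We use the following facts from \cite[Section 2.2 and Lemma 3.1]{BEKYY}. The isotropic local law outside the spectrum states that, for deterministic unit vectors $u,v$ and $\delta\le\kappa\lesssim1$,
\begin{equation}\label{law}
u^\top G_\kappa v-m_\kappa u^\top v\prec n^{-1/2}\kappa^{-1/4},\qquad m_\kappa=1+\tfrac\kappa2-\sqrt{\kappa+\kappa^2/4}\in[1-\sqrt\kappa,1].
\end{equation}
The error is of order $\delta$ when $\kappa$ is of order $\delta$. Rigidity states that $h_i$ is within $O_\prec(n^{-2/3}\min\{i,n+1-i\}^{-1/3})$ of the corresponding semicircle quantile. It gives $\frac\delta2I\preceq H_\delta\preceq5I$, and $h_i=(1+o(1))(3\pi i/2n)^{2/3}$ for $n^{1/10}\le i\le\sqrt n$. It also gives
\begin{equation}\label{sums}
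\delta\sum_iF(h_i/\delta)=\frac1\pi\int_0^\infty F(x)\sqrt x\,dx+o(1)
\end{equation}
for continuous $F$ with $F(x)=O(x^{-2})$ at infinity. In particular $\|\rho_*\|_2\le3\delta$ and
\begin{equation}\label{star}
\Tr\rho_*\sim1,\qquad \ip H{\rho_*}\sim\tfrac37\mu,\qquad\|\rho_*\|_F^2\sim\tfrac47\mu,\qquad\rank\rho_*\sim r_*.
\end{equation}
These facts remain valid after one or two vertices are deleted. If $w$ has independent uniform entries $\pm n^{-1/2}$ and is independent of $b$ and $B$, then
\begin{equation}\label{quad}
b^\top w\prec\|b\|/\sqrt n,\qquad w^\top Bw-\Tr(B)/n\prec\|B\|_F/n.
\end{equation}
Finally, an $\ell$-Lipschitz function of standard Gaussians, or a convex $\ell$-Lipschitz function of independent signs, deviates from its median by more than $t$ with probability at most $4e^{-ct^2/\ell^2}$ \cite{Led}.

\begin{lem}\label{kkt}
Suppose $R$ is feasible and $SR=0$. Then $e^\top\lambda=-n\nu(X)$, and $\ip S{X'}=n(\nu(X')-\nu(X))$ for all feasible $X'$. Also $(H+\Lambda)R=e\eta^\top$ for some vector $\eta$. If $\nu(X)\lesssim\delta$ and $\|\rho\|_2\le\frac12$, then $\|\lambda\|^2\lesssim n\delta$ and $\|\eta\|^2\lesssim\delta$.
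\end{lem}
\begin{proof}
The identities follow from $\ip SX=0$ and $J(H+\Lambda)R=JSR=0$. Since $J\circ X=I-\rho$, we have $(I-\rho)\lambda=-\diag(JHRR^\top)$. The bounds follow from $\|HR\|_F^2\lesssim\ip{H_\delta}X+n\delta^2\lesssim n\delta$.
\end{proof}

\section{Relation between low-energy matrices and random subspaces}\label{s2}
In this section $q=\lceil bp\rceil$ for an arbitrary fixed $b\ge1$. The columns of $U\in\R^{n\times q}$ are eigenvectors for $h_1,\dots,h_q$, scaled so that $U^\top U=nI$.

\subsection{Admissible matrices}
\begin{defi}
A matrix $Y$ with $n$ rows is \emph{$K$-admissible} if $\En(Y)\le K$, $\|Y\|_2^2\le Kn$, and at least one of the following holds:
\[
\text{(a) }\ Y^\top H_\delta Y\preceq Kn\delta I,\qquad\qquad\text{(b) }\ \max_i\|Y_i\|^2\le Kp.
\]
\end{defi}
We omit $K$ when it is some fixed constant. Condition (a) is equivalent to $YY^\top\preceq Kn\delta G$. The matrix $U$ is admissible.

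\begin{lem}\label{four}
Fix $K$. Whp, $|YY^\top|_4^4\le n^{3-1/16}$ for every $K$-admissible $Y$.
\end{lem}
\begin{proof}
If $0\preceq X\preceq Q$, the Schur product theorem shows that $\sum X_{ij}^4$ does not decrease when any of its four factors is replaced by $Q_{ij}$. In particular $|\cdot|_4$ is monotone on the semidefinite cone. Below, $\kappa$ runs over $O(\log n)$ values $\delta,2\delta,4\delta,\dots$.

In case (a), let $P_\kappa$ be the spectral projector of $H$ for $(\kappa/2,\kappa]$, or for $(-\infty,\delta]$ when $\kappa=\delta$. Then $YY^\top\preceq O(\log n)\sum_\kappa P_\kappa YY^\top P_\kappa$. Each summand $X$ satisfies
\[
X\preceq2K\frac{n\delta}\kappa P_\kappa\preceq Q:=12Kn\delta(G_\kappa-G_{2\kappa}),\qquad\Tr X\lesssim\frac n\kappa,\qquad\|X\|_F^2\lesssim\frac{n^2\delta}{\kappa^2}.
\]
By \eqref{law}, $Q_{ii}\prec n\delta\kappa^{1/2}$ and $Q_{ij}^2\prec n\delta^2\kappa^{-1/2}$ for $i\ne j$. Therefore
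\[
|X|_4^4\le\|X\|_F^2\max_{i\ne j}Q_{ij}^2+\Tr(X)\max_iQ_{ii}^3\prec n^3\delta^3\kappa^{-5/2}+n^4\delta^3\kappa^{1/2}\lesssim n^{2.8}.
\]

In case (b), rotate the columns so that $Y^\top H_\delta Y$ is diagonal. Let $Y_\kappa$ collect the columns with energy in $(\kappa/2,\kappa]$, or in $[0,\delta]$ when $\kappa=\delta$. Then $YY^\top=\sum_\kappa Y_\kappa Y_\kappa^\top$. Each summand $X$ has $\Tr X\lesssim n/\kappa$ and $\|X\|_F^2\lesssim n^2/\kappa$. Its entries are $O(p)$, so $|X|_4^4\lesssim n^{2.8}/\kappa$. Moreover $X\preceq Q:=(K+1)n\kappa G_\kappa$, so \eqref{law} gives
\[
|X|_4^4\le\sum_{i,j}X_{ij}^3Q_{ij}\prec n^{1/2}\kappa^{3/4}\|X\|_F|X|_4^2+n\kappa p^2\Tr X.
\]
Hence $|X|_4^4\prec n^3\kappa^{1/2}+n^{2.8}$. The smaller of the two bounds is $O_\prec(n^{3-1/15})$.
\end{proof}

\subsection{The comparison theorem}
Let $W^{g}$ be a GOE matrix with off-diagonal variance $1/n$. For a bounded set $\mathcal A\subset\R^{n\times2q}$ of positive measure, put
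\[
F(W,\mathcal A)=\log\int_{\mathcal A}\exp\Big(-\tfrac12\ip{(2+\delta)I-W}{RR^\top}\Big)\,dR.
\]
The normalized integrand is the Gibbs measure on $\mathcal A$. Let $\mathcal C=\{R:|RR^\top|_4^4\le n^{3-1/20}\}$.

\begin{lem}\label{lind}
Uniformly over deterministic $\mathcal A\subset\mathcal C$, we have $\E F(W,\mathcal A)-\E F(W^g,\mathcal A)=o(n)$.
\end{lem}
\begin{proof}
By H\"older's inequality, deleting the diagonal of $W$ or $W^g$ changes $\E F$ by $O(n^{1-1/80})$. After this deletion, interpolate by $\sqrt t\,W+\sqrt{1-t}\,W^g$. For $i<j$ put $\xi=\sqrt nW_{ij}$, and let $\phi(s)$ be the value of $F$ when $\sqrt t\xi$ is replaced by $s$. Gaussian integration by parts gives
\[
\frac d{dt}\E F=\frac1{2\sqrt t}\sum_{i<j}\E\big[\xi\phi'(\sqrt t\xi)-\sqrt t\,\phi''(\sqrt t\xi)\big].
\]
By the trapezoidal rule, the average of the bracket over $\xi$ is $O(t^{3/2}\sup_{|s|\le\sqrt t}|\phi''''(s)|)$.

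The number $\phi''''(s)$ is the fourth cumulant of $x=(RR^\top)_{ij}/\sqrt n$ under the Gibbs measure $\langle\cdot\rangle_s$, so it is $O(\langle x^4\rangle_s)$. This measure is an exponential tilt in $x$. Thus $\langle x_+^4\rangle_s$ increases and $\langle x_-^4\rangle_s$ decreases with $s$, and
\[
\sup_{|s|\le\sqrt t}\langle x^4\rangle_s\le2\E_\xi\langle x^4\rangle_{\sqrt t\xi}.
\]
All pairs $i<j$ now involve the same Gibbs measure. Hence the derivative is $O(n^{-2}\E\langle|RR^\top|_4^4\rangle)=O(n^{1-1/20})$.
\end{proof}

Given $W$, let $N=[N_1,N_2]\in\R^{n\times2q}$ have independent Gaussian columns with mean zero and covariance $G$. We have $\Tr G\sim n$, $\|G\|_2\le2p$ and $pq=o(n)$. The Hanson--Wright inequality and a net of the sphere in $\R^{2q}$ show that, for each admissible $Y\in\R^{n\times q}$,
\begin{equation}\label{gram}
\|N^\top N-nI\|_2=o(n),\qquad\|[U,Y]^\top N\|_2=o(n)
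\end{equation}
with probability $1-o(1)$ over $N$.

\begin{theo}\label{compare}
Fix $K,\beta\ge1$ and $0<E<2\alpha$. Let $\mathcal S$ be a deterministic set of $2q$-dimensional subspaces of $\R^n$ with Haar measure at most $e^{-\alpha n}$. Whp, every $K$-admissible $Y\in\R^{n\times q}$ with $\En(Y)\le E$ satisfies
\[
\mathbb P_N\Big(\range\big[\sqrt\beta\,U+N_1,\ Y+N_2\big]\in\mathcal S\Big)\le\tfrac12.
\]
\end{theo}
\begin{proof}
For a small $\zeta>0$ and a large constant $K_1$, define
\[
\mathcal G=\{R=[R^1,R^2]:\ (R^1)^\top R^1\succeq(\beta+1-\zeta)nI,\ \|R\|_2^2\le K_1n\},
\]
where both blocks have $q$ columns. Put $\mathcal B=\{R\in\mathcal G\cap\mathcal C:\range R\in\mathcal S\}$, and let $\gamma$ be the law of $N$.

\medskip\noindent{\bf Step 1.} Whp, $\gamma(\mathcal B)\le e^{-\alpha n+o(n)}\gamma(\mathcal G)$.

We may assume that $\mathcal B$ has positive measure. The Gibbs measure on $\mathcal G$, averaged over $W^g$, is invariant under left multiplication by orthogonal matrices. It therefore gives mass at most $e^{-\alpha n}$ to $\mathcal B$.

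The same measure gives mass $1-o(1)$ to $\mathcal C$. Indeed, $RR^\top\preceq K_1nP$ for a uniformly random projector $P$ of rank $2q$, and $\E|nP|_4^4\lesssim n^2q^2+nq^4\lesssim n^{2.8}$. By Markov's inequality, whp
\[
F(W^g,\mathcal B)\le F(W^g,\mathcal G\cap\mathcal C)-\alpha n+o(n).
\]
For $\mathcal A\subset\mathcal G$, the function $F(\cdot,\mathcal A)$ is convex and $O(\sqrt{np})$-Lipschitz in the standardized matrix entries. So its fluctuations are $o(n)$ in both ensembles. Lemma~\ref{lind} now transfers the last inequality to $W$, which proves the claim.

\medskip\noindent{\bf Step 2.} Whp, $\gamma(\mathcal G)\le\exp(-\frac12(\beta-2\zeta)n\En(U)+o(n))$.

Let $P$ now project onto the first $\lfloor\sqrt n\rfloor$ eigenvectors of $H$, so that $\|(I-P)G\|_2\lesssim n^{1/3}$. By \eqref{gram}, $(I-P)N_1$ lies in the ball $\{\|\cdot\|_2^2\le(1+\zeta/2)n\}$ with probability at least $\frac12$. By Gaussian concentration, its squared Frobenius distance to this ball is at most $n^{1.35}$, except with probability $e^{-n^{1.01}}$. Outside this exceptional event,
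\[
N_1^\top(I-P)N_1\preceq(1+\zeta)nI+\Delta,\qquad\Delta\succeq0,\qquad\Tr\Delta=o(np).
\]
If also $N\in\mathcal G$, then $N_1^\top PN_1\succeq(\beta-2\zeta)nI-\Delta$. Let $s_1\ge\dots\ge s_q$ be the eigenvalues of $N_1^\top PN_1$. Von Neumann's trace inequality gives
\[
n\En(PN_1)\ge\sum_{i\le q}(h_i+\delta)s_i\ge(\beta-2\zeta)n\En(U)-(h_q+\delta)\Tr\Delta .
\]
The last term is $o(n)$. The left side is a chi-square variable with $q\lfloor\sqrt n\rfloor=o(n)$ degrees of freedom, so Chernoff's bound proves the claim.

\medskip\noindent{\bf Step 3.} Suppose that some $Y$ violates the theorem, and put $R^0=[\sqrt\beta U,Y]$.

By \eqref{law}, $\E_N|NN^\top|_4^4\lesssim\sum_{i,j}(q^4G_{ij}^4+q^2)\lesssim n^{2.8}$. Lemma~\ref{four}, monotonicity of $|\cdot|_4$ and \eqref{gram} show that $R^0+N\in\mathcal G\cap\mathcal C$ with probability $1-o(1)$. So $R^0+N\in\mathcal B$ with probability at least $\frac13$. Shifting the Gaussian measure gives
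\[
\gamma(\mathcal B)=\E_N\Big[1_{\mathcal B}(R^0+N)\,e^{-n\En(R^0)/2-\ip{H_\delta R^0}N}\Big]\ge\exp\Big(-\frac n2\big(\beta\En(U)+E\big)-O(\sqrt n)\Big),
\]
because $\ip{H_\delta R^0}N$ has variance $n\En(R^0)=O(n)$. Steps 1 and 2 then give $E/2\ge\alpha-\zeta\En(U)-o(1)$. Since $\En(U)\lesssim1$, this is false for small $\zeta$.
\end{proof}

\subsection{Estimates for the diagonal mapping}
For $M\ge1$ define a seminorm on $n\times n$ matrices by
\[
[\Theta]_M=\max\{d^\top\diag(\Theta):\ e^\top d=0,\ \|d\|\le\sqrt n,\ \|d\|_\infty\le M\}.
\]
It satisfies $[\Theta]_M\le\sqrt n\,\|J\diag(\Theta)\|$. Lemma~\ref{haar} bounds this seminorm from both sides on a uniformly random subspace. We now transfer those bounds to $H$.

\begin{prop}\label{three}
For each $\eps\in(0,\frac1{10})$ there are $M_0\ge1$, $E_0>0$ and $E_1\ge1$, depending only on $\eps$, with the following property. For any fixed $K$ and $b$, each statement below holds whp for all $K$-admissible $Y$ with $j\le q$ columns.
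\begin{itemize}
\item[(i)] If $\|Y\|_2^2\le n$, $\En(Y)\le E_0$ and $V=[U,Y]$, then for all symmetric $B$,
\[
[VBV^\top]_{M_0}\ge\sqrt2\,\|VBV^\top\|_F-\eps n\|B\|_F.
\]
\item[(ii)] Fix $E\ge1$ and a deterministic $M\in[1,\sqrt p]$. If $\En(Y)\le E$, then for an absolute constant $c_1$,
\[
[YY^\top]_M\le c_1(n+\|Y\|_2^2)(\sqrt{jE}+ME).
\]
\item[(iii)] If $U^\top Y=0$, $\|Y\|_2^2\le\eps n$ and $\En(Y)\le E_1$, then for all $A$ with $\|A\|_2\le K$,
\[
[UAY^\top]_{M_0}\le(1+10\eps)\,n\sqrt{E_1}\,\|A\|_F+o(n\sqrt p).
\]
\end{itemize}
\end{prop}
\begin{proof}
Pad $Y$ with zero columns. In each part, $\mathcal S$ is the set of subspaces on which the relevant bound of Lemma~\ref{haar} fails. Once $W$ satisfies Theorem~\ref{compare}, we fix $Y$, the coefficient matrix and, for the upper bounds, a maximizing vector $d$. Put $D=\Diag(d)$. We may then choose $N$ so that the range avoids $\mathcal S$ and any given event of probability $\frac34$ also occurs.

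(i) Take $M_0$ and $\alpha$ from Lemma~\ref{haar}(i) with $\eps/4$. Put $E_0=\alpha/\beta$ and apply Theorem~\ref{compare} to $\sqrt\beta Y$. For $R=\sqrt\beta V+N$ we have $\beta^{-1}RBR^\top=VBV^\top+\Delta$, where
\[
\Delta=\beta^{-1/2}(NBV^\top+VBN^\top)+\beta^{-1}NBN^\top.
\]
By \eqref{gram}, $\|\Delta\|_F\lesssim\beta^{-1/2}n\|B\|_F$. Also $\E_N\|\diag(NBV^\top)\|^2\le2\|VB\|_F^2$, and \eqref{law} gives
\[
\E_N\|J\diag(NBN^\top)\|^2\le\sum_i\big(2G_{ii}^2\|B\|_F^2+(G_{ii}-m_\delta)^2(\Tr B)^2\big)\lesssim n\|B\|_F^2.
\]
So we can choose $N$ with $[\Delta]_{M_0}\lesssim\beta^{-1/2}n\|B\|_F$. The constants are absolute for large $n$. A large $\beta=\beta(\eps)$ proves (i).

(ii) Take $\beta=1$ and $x=E+10$ in Lemma~\ref{haar}(ii), with accuracy $\frac1{20}$. Let $N'$ be the first $j$ columns of $N_2$, and let $\Theta=(Y+N')(Y+N')^\top$. Then $\|\Theta\|_2\le4(n+\|Y\|_2^2)$ and $\|\Theta\|_F\le\sqrt j\|\Theta\|_2$, so $[\Theta]_M$ obeys a bound of the stated form. The difference $d^\top\diag(\Theta-YY^\top)$ has mean $j\,d^\top\diag(G)\prec jn\delta$ and variance $O(jM^2np)$. It is therefore $o(n\sqrt j)$ with probability $1-o(1)$.

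(iii) Take $\beta=1/\eps$ and $x=E_1/2+\log(4/\eps)+1$. Choose $E_1$ so large that $2x\le(1+\eps)E_1$. Put $R^1=\sqrt\beta U+N_1$ and $R^2=Y+N_2$, and let $\Theta$ be the symmetric part of $R^1A(R^2)^\top$. By \eqref{gram}, $\|(R^1)^\top R^2\|_2=o(n)$. Hence
\[
\|\Theta\|_F^2\le\tfrac12(\beta+1)(1+\eps+o(1))\,n^2\|A\|_F^2,\qquad\|\Theta\|_2\lesssim n.
\]
The variable $d^\top\diag(\Theta)$ has mean $\sqrt\beta\,d^\top\diag(UAY^\top)$ and variance $O(np^2)$. Apply Lemma~\ref{haar}(ii) and divide by $\sqrt\beta$.
\end{proof}

\begin{coro}\label{huber}
Fix $K,E\ge1$. Whp the following holds for every $K$-admissible $Y$ with at most $p$ columns, $\|Y\|_2^2\le n$ and $\En(Y)\le E$. Write $y=\delta\diag(YY^\top)$ as $\bar ye+u+s$, where $\bar y$ is the mean of $y$ and $u$ is $y-\bar ye$ clipped to $[-1,1]$. Then, for an absolute constant $c_2$,
\[
\|u\|^2+\|s\|_1\le c_2En\delta .
\]
\end{coro}
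\begin{proof}
The left side equals $t:=u^\top(y-\bar ye)$. Suppose $t\ge En\delta$. Then $d=\frac12\sqrt{n/t}\,Ju$ is allowed in $[\cdot]_M$ with $M=\sqrt{p/E}$. Proposition~\ref{three}(ii) gives $\frac12\sqrt{nt}=d^\top y\le4c_1n\sqrt{E\delta}$.
\end{proof}

\section{The optimal solution of the SDP}\label{s3}
\subsection{A quadratic growth inequality}
Let $S_*=(\min\{H,2\mu\}-\mu I)_+$, defined through the eigenvalues of $H$. The next proposition allows slightly infeasible matrices, which are needed in Section~\ref{s4}.

\begin{prop}\label{growth}
Fix $K$. Whp the following holds for every $X=X'+X''$ such that $X',X''\succeq0$ and
\[
X'\preceq Kn\delta^2G,\quad\diag(X'')\le e,\quad\|\diag(X)-e\|_1\le Kn\delta,\quad\ip HX\le Kn\delta.
\]
With $\rho=X/n$,
\[
\ip H\rho\ge\nu_*+\tfrac12\|\rho-\rho_*\|_F^2+\ip{S_*}\rho-o(\delta).
\]
\end{prop}
\begin{proof}
Put $\widehat H=(H-2\mu I)_+$, so that $H=\widehat H+\mu I-\rho_*+S_*$. By \eqref{star} and $\Tr\rho=1+o(1)$, it suffices to prove
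\begin{equation}\label{goal}
\tfrac12\|\rho\|_F^2\le\ip{\widehat H}\rho+o(\delta).
\end{equation}
Enlarge $K\ge1$ so that $\ip{H_\delta}X\le Kn\delta$. Let $Z=tpX$, where $t\in(0,1]$ is maximal subject to $\|Z\|_F\le2Kn\sqrt p$. We will show that
\begin{equation}\label{goal2}
\sqrt2\,\|Z\|_F\le2\big(\Tr(Z)\ip{\widehat H}Z\big)^{1/2}+o(n\sqrt p).
\end{equation}
The right side is at most $(2\sqrt K+o(1))n\sqrt p$. This forces $t=1$, and squaring then gives \eqref{goal}.

Fix $\eps$, take $M_0,E_0,E_1$ from Proposition~\ref{three}, and put $g_1=\max\{1,K/E_0\}$. Call a matrix \emph{negligible} if its Frobenius norm and its seminorm $[\cdot]_{M_0}$ are both at most $\eps n\sqrt p$. By Proposition~\ref{three}(ii), we can fix $g\ge2K$ so large that $YY^\top$ is negligible for every admissible $Y$ satisfying
\begin{equation}\label{negl}
Y\text{ has at most }Kp/g\text{ columns},\qquad\En(Y)\le2K,\qquad\|Y\|_2^2\le g_1n.
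\end{equation}
Then fix $b$ so large that $2g\delta/h_q\le\eps^2/E_1$. Put $P=UU^\top/n$ and $P^\perp=I-P$. We split $Z$ into four parts.

\medskip\noindent{\bf Step 1.} Factor $tpX''$ into columns that are orthogonal with respect to $H_\delta$. At most $Kp/g$ of them have energy above $g\delta$. Let $Z_1$ be the sum of their outer products. Then $Z_0=Z-Z_1$ satisfies $0\preceq Z_0\preceq2gn\delta G$.

Write $Z_1=Z_2+Z_3$, where $Z_2$ is the spectral part of $Z_1$ with eigenvalues above $g_1n$. A factor of $Z_3$ satisfies (b) and \eqref{negl}, so $Z_3$ is negligible.

\medskip\noindent{\bf Step 2.} Write $Z_2=Y_2\Gamma Y_2^\top$ with $Y_2^\top Y_2=nI$ and $\Gamma\succeq g_1I$. Then $Y_2$ satisfies (b) and has energy at most $K/g_1\le E_0$. The matrix $\Theta=PZ_0P+Z_2$ equals $[U,Y_2]B[U,Y_2]^\top$ for a block diagonal $B$ with $n\|B\|_F\le2\|Z\|_F$. Proposition~\ref{three}(i) gives
\begin{equation}\label{low}
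[\Theta]_{M_0}\ge\sqrt2\|\Theta\|_F-4K\eps n\sqrt p.
\end{equation}

\noindent{\bf Step 3.} The matrix $H_\delta^{1/2}P^\perp Z_0P^\perp H_\delta^{1/2}$ has norm at most $2gn\delta$ and trace at most $Kn$. So it is a convex combination of matrices $2gn\delta Q$, where $Q\preceq P^\perp$ is a projector of rank at most $Kp/g$. Thus $P^\perp Z_0P^\perp$ is a convex combination of matrices $YY^\top$ for which $Y$ satisfies (a) and \eqref{negl}. It is negligible.

\medskip\noindent{\bf Step 4.} Factor $Z_0=TT^\top$, and rotate so that $PT$ vanishes beyond its first $q$ columns. Let $UA$ and $Y$ be the first $q$ columns of $PT$ and $P^\perp T$. Then $PZ_0P^\perp=UAY^\top$, and
\[
n\|A\|_F^2\le\Tr Z,\qquad\|A\|_2^2\le4g,\qquad Y^\top H_\delta Y\preceq2gn\delta I,\qquad\|Y\|_2^2\le\eps^2n/E_1.
\]
In particular $\|UAY^\top\|_F\le2\eps n\sqrt p$. Our choice of $b$ also gives $n\En(Y)\le(1+\eps)\ip{\widehat H}Z$. Apply Proposition~\ref{three}(iii) to $(E_1/(\En(Y)+\eps))^{1/2}Y$. The result is
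\begin{equation}\label{cross}
[UAY^\top]_{M_0}\le\big(\Tr(Z)\ip{\widehat H}Z\big)^{1/2}+O(\sqrt\eps)\,n\sqrt p,
\end{equation}
where the constant depends only on $K$.

Finally,
\[
Z=\Theta+(UAY^\top+YA^\top U^\top)+P^\perp Z_0P^\perp+Z_3 .
\]
So $\|Z-\Theta\|_F\le6\eps n\sqrt p$. The assumption on $\diag(X)$ gives $[Z]_{M_0}\le M_0Kn$. Combining this with \eqref{low} and \eqref{cross} proves \eqref{goal2} with error $O(\sqrt\eps)n\sqrt p$, and $\eps$ is arbitrary.
\end{proof}

\subsection{The optimal value and the lower bound on the rank}
The lower bound $\nu_*$ is attained asymptotically. We prove this in Appendix~\ref{appB}.

\begin{prop}\label{trial}
Whp there is a matrix $R_0$ with unit rows such that $R_0^\top e=0$, $\|R_0\|_2^2\lesssim n\delta$ and $\nu(R_0R_0^\top)\le\nu_*+o(\delta)$.
\end{prop}

\begin{theo}\label{primal}
Whp, $\bar\nu=\nu_*+o(\delta)$, and every feasible $X$ with $\nu(X)\lesssim\delta$ satisfies
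\begin{equation}\label{close}
\tfrac12\|\rho-\rho_*\|_F^2\le\nu(X)-\bar\nu+o(\delta),\qquad\|\rho\|_F\lesssim\sqrt\delta .
\end{equation}
If $\nu(X)=\bar\nu+o(\delta)$, then $\|\rho-\rho_*\|_*=o(1)$ and $\rank X\ge(1-o(1))r_*$.
\end{theo}
\begin{proof}
Since $\nu(X)\ge\ip H\rho$, the first assertions follow from Propositions~\ref{growth} and~\ref{trial}. Suppose $\nu(X)=\bar\nu+o(\delta)$, so that $\|\rho-\rho_*\|_F=o(\sqrt\delta)$. The matrix $\rho-\rho_*$ has trace $o(1)$ and $O(p)$ negative eigenvalues. Hence its nuclear norm is $o(1)$. By rigidity, the squared distance from $\rho_*$ to the matrices of rank at most $(1-\eps)r_*$ is at least $c(\eps)\delta$. This gives the rank bound.
\end{proof}

\section{The dual slack matrix}\label{s4}
Theorem~\ref{primal} does not exclude many tiny eigenvalues of an optimal solution. To bound its exact rank we study the kernel of $\bar S$.

\subsection{A uniform bound on the multipliers}
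The bound $\|\bar\lambda\|^2\lesssim n\delta$ allows $n^{3/5}$ negative multipliers of constant size. We exclude them by a cavity argument, in which the interactions of one vertex are removed and restored.

\begin{lem}\label{cavity}
Whp, $\min_i\bar\lambda_i\ge-o(1)$.
\end{lem}
\begin{proof}
Fix $\kappa\in(0,1)$. All estimates below are uniform in $i$. Let $w$ be column $i$ of $W$ with entry $i$ set to zero. Let $W'$ be $W$ with row and column $i$ set to zero, and define $H'$ and $C'$ from $W'$. For feasible $R$,
\begin{equation}\label{diff}
\ip C{RR^\top}=\ip{C'}{RR^\top}-2R_i^\top R^\top w-W_{ii}.
\end{equation}
Put $y=(H'+\kappa I)^{-1}w$. Then $y_i=0$, and \eqref{law} and \eqref{quad} give
\[
\|y\|_\infty\prec n^{-1/2},\qquad e^\top y\prec1,\qquad y^\top Hy=y^\top H'y\le w^\top y=m_\kappa+o(1).
\]

Let $f,f'$ be the minimum values for the costs $C,C'$. Let $R,R'$ be optimal factors, with multipliers $\lambda=\bar\lambda$ and $\lambda'$. Choose $R'$ as a function of $W'$. By \eqref{diff} the two objectives differ by $O(\sqrt n)=o(n\delta)$, so \eqref{close} applies to both factors. In particular their squared spectral norms are $O(n\sqrt\delta)$. The proof of Lemma~\ref{kkt} applies to both problems. Row $i$ of the equation $(H+\Lambda)R=e\eta^\top$, its primed version and \eqref{quad} give
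\[
R_i^\top R^\top w=2+\lambda_i+o(1),\qquad2+\lambda_i'=o(1),\qquad\|R'^\top w\|=1+o(1).
\]

We claim that for any unit vector $u$ and either sign there is a feasible
\[
\widehat R=R\pm yu^\top+e_i(u-R_i)^\top+\Delta,\qquad\widehat R^\top e=R^\top e,\qquad\sum_j(1+|\lambda_j|)\|\Delta_j\|^2=o(1).
\]
Start with $\Delta=0$ and normalize the rows. This moves row $j$ by $O_\prec(n^{-1/2}|u^\top R_j|+n^{-1})$. The sum of the rows is then within $O_\prec(\sqrt n\,\delta^{1/4})$ of $R^\top e$. Lemma~\ref{repair} restores this sum while moving each row by $O_\prec(n^{-1/2}\delta^{1/4})$. The claim follows from $\|\lambda\|_1\lesssim n\sqrt\delta$, which also gives $\sum_j|\lambda_j|y_j^2=o(1)$.

Passing from $R$ to $\widehat R$ increases the cost by exactly $\ip{H+\Lambda}{(\widehat R-R)(\widehat R-R)^\top}$. The same statements hold for the primed problem.

Use $R'$, the plus sign and $u=R'^\top w/\|R'^\top w\|$. The $C'$-cost increases by $y^\top Hy+o(1)$, since row $i$ of $H'+\Lambda'$ is $(2+\lambda_i')e_i^\top$. By \eqref{diff},
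\[
f\le f'+y^\top Hy-2-2w^\top y+o(1)\le f'-2-m_\kappa+o(1).
\]
Next use $R$, the minus sign and $u=R_i$. In the same way,
\[
f'\le f+y^\top Hy+2(2+\lambda_i)-2w^\top y+o(1)\le f+4+2\lambda_i-m_\kappa+o(1).
\]
Adding the two inequalities gives $\lambda_i\ge m_\kappa-1-o(1)\ge-\sqrt\kappa-o(1)$, and $\kappa$ is arbitrary.
\end{proof}

It follows that for all $\psi\in\V$,
\begin{equation}\label{dom}
\psi^\top H_\delta\psi+\sum_i|\bar\lambda_i|\psi_i^2\le\psi^\top\bar S\psi+o(1)\|\psi\|^2.
\end{equation}

\subsection{Counting the small eigenvalues}
\begin{theo}\label{dual}
For each $\eps\in(0,\frac14)$ there is $\sigma\in(0,1)$ such that, whp, the restriction of $\bar S$ to $\V$ has at most $r_*+4\eps p$ eigenvalues in $[0,\sigma\delta]$.
\end{theo}
\begin{proof}
Suppose otherwise, and put $j=\lfloor\eps p\rfloor$. Intersect the corresponding eigenspace with the orthogonal complement of the first $\lceil r_*\rceil+j$ eigenvectors of $H$. We obtain a $2j$-dimensional subspace of $\V$ on which
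\[
\psi^\top\bar S\psi\le\sigma\delta\|\psi\|^2,\qquad\psi^\top S_*\psi\ge c\delta\|\psi\|^2,
\]
where $c=c(\eps)>0$. Fix a large $E$ and diagonalize the quadratic form $H_\delta$ on this subspace. At least $j$ of its eigenvalues lie on one side of $E\delta$. So there is a matrix $Y$ with $j$ columns in the subspace that satisfies one of
\begin{align*}
\text{Case 1:}&\quad Y^\top H_\delta Y=En\delta I,\quad Y^\top Y\preceq nI;\\
\text{Case 2:}&\quad Y^\top H_\delta Y\preceq En\delta I,\quad Y^\top Y=nI.
\end{align*}
In both cases Corollary~\ref{huber} gives $y=\delta\diag(YY^\top)=\bar ye+u+s$ with $\|u\|^2+\|s\|_1\le c_2En\delta$. Since $y\ge0$ and $\bar y\le1$, we have $s\ge0$. Lemma~\ref{cavity} then gives $\bar\lambda^\top s\ge-o(n\delta)$.

\medskip\noindent{\bf Case 1.} By Lemma~\ref{kkt},
\[
n\delta\ge\delta\ip{\bar S}{YY^\top}\ge\delta\ip H{YY^\top}+\bar\lambda^\top y\ge\big(\eps E/2-O(\sqrt E)\big)n\delta,
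\]
with an absolute implied constant. We fix $E$ so large that this is impossible.

\medskip\noindent{\bf Case 2.} Let $\bar X=\bar R\bar R^\top$ be optimal and let $t\in(0,\frac14)$. Put $a_i=\sqrt{1-t(\bar y+u_i)}$ and
\[
X=\Diag(a)\bar X\Diag(a)+t\delta YY^\top.
\]
Then $\diag(X)=e+ts$. Write $a=a_0e+v$ with $a_0=\sqrt{1-t\bar y}$, so that $|v_i|\le t|u_i|$. We have $\ip{H+\bar\Lambda}{\bar X}\le0$ and $(H+\bar\Lambda)\bar R=e\eta^\top$. Therefore
\[
\ip{H+\bar\Lambda}{\Diag(a)\bar X\Diag(a)}\le2|v^\top\bar R\eta|+\sum_i(5+|\bar\lambda_i|)v_i^2\le(c_3t^2+o(1))n\delta,
\]
where $c_3=c_3(E)$. Here we used $\|\bar R\|_2\lesssim\sqrt n\,\delta^{1/4}$, $\|\eta\|\lesssim\sqrt\delta$ and $\sum_i|\bar\lambda_i|u_i^2\le\|\bar\lambda\|\|u\|$. It follows that
\[
\ip HX=\ip{H+\bar\Lambda}X-\bar\lambda^\top(e+ts)\le n\bar\nu+(c_3t^2+t\sigma+o(1))n\delta.
\]
Proposition~\ref{growth} applies with $X'=t\delta YY^\top$ and gives $\ip HX\ge n\bar\nu+(tc\eps-o(1))n\delta$. Hence $c\eps\le c_3t+\sigma+o(1)$. This is false for small fixed $t$ and $\sigma$.
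\end{proof}

\section{Second order stationary points are globally optimal}\label{s5}
Let $R\in\R^{n\times r}$ satisfy \eqref{sosp}, and let $\bar X$ be an optimal solution. All statements in this section hold whp, simultaneously for all such $R$ and $r$. By Lemma~\ref{kkt},
\[
\gap:=n(\nu(X)-\bar\nu)=\ip{\bar S}X=-\ip S{\bar X}.
\]
We show in turn that the gap is $O(n\delta)$, that it is $o(n\delta)$, and that it is zero. Let $\theta_1\ge\dots\ge\theta_r$ be the eigenvalues of $R^\top R/n$.

\subsection{Two consequences of second order stationarity}
Put $|x|_\lambda^2=\sum_i(1+|\lambda_i|)x_i^2$. Take $v\in\V$ and a unit vector $a\in\R^r$, and put $\psi=Ra$. Suppose $(I-\rho)z=v\circ\psi$. Then $V=va^\top-J\Diag(z)R$ is allowed in \eqref{sosp}.

If $\|\lambda\|_1\lesssim n$, then $J$ is bounded in the norm $|\cdot|_\lambda$, and $|x^\top(H+\Lambda)x'|\le5|x|_\lambda|x'|_\lambda$. Expanding $\ip S{VV^\top}\ge0$ then gives
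\begin{equation}\label{test}
-v^\top Sv\lesssim|(JSv)^\top(z\circ\psi)|+|z|_\lambda^2,\qquad z=v\circ\psi+\rho z,\qquad\|\rho z\|_\infty\le\|z\|/\sqrt n.
\end{equation}
The first lemma adapts the random direction argument of \cite{MMMO} to the balance constraint.

\begin{lem}\label{crude}
If $r\ge3$, then $\|\lambda\|_1\lesssim n$ and $\gap\lesssim n/r$.
\end{lem}
\begin{proof}
Use $V=(e_i-e_j)a^\top$ in \eqref{sosp}, with $a$ orthogonal to $R_i$ and $R_j$. This gives $\lambda_i+\lambda_j\ge-10$ for $i\ne j$. Since $e^\top\lambda\le n$, we get $\min_i\lambda_i\ge-O(1)$, and hence $\|\lambda\|_1\lesssim n$.

At most one eigenvalue of $\rho$ exceeds $\frac12$. Given $v$, choose a hyperplane of vectors $a$ for which $v\circ Ra$ is orthogonal to a leading eigenvector of $\rho$. Draw $a$ uniformly from its unit sphere. Then $z$ exists with $\|z\|\le2\|v\circ\psi\|$. Also $\E\psi_i^2\lesssim1/r$ and $\E\psi_i^4\lesssim1/r^2$. The last two relations in \eqref{test} give
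\[
\E|z|_\lambda^2\lesssim|v|_\lambda^2/r,\qquad\E|z\circ\psi|_\lambda\lesssim|v|_\lambda/r .
\]
Since $JSv=J(H+\Lambda)v$, we obtain $-v^\top Sv\lesssim|v|_\lambda^2/r$. Sum this over the columns of $\bar X^{1/2}$.
\end{proof}

From now on $r\ge(1+\eps)r_*$. Lemma~\ref{crude}, Theorem~\ref{primal} and Lemma~\ref{kkt} give
\begin{equation}\label{apriori}
\nu(X)\lesssim\delta,\qquad\|\rho\|_F\lesssim\sqrt\delta,\qquad\|\lambda\|^2\lesssim n\delta.
\end{equation}

\begin{lem}\label{mult}
Let $Z=\bar X^{1/2}-X^{1/2}$. For every unit vector $a$ and $\psi=Ra$,
\[
\gap\lesssim\|\psi\|\,\|\Diag(\psi)Z\|_F+\psi^\top\bar S\psi+o(1)\|\psi\|^2 .
\]
\end{lem}
\begin{proof}
We have $\|Z_i\|\le2$, $\gap=-\ip S{ZZ^\top}$ and $JSZ=J(\Lambda-\bar\Lambda)\bar X^{1/2}$. So row $i$ of $JSZ$ has norm $O(1+|\lambda_i|+|\bar\lambda_i|)$, and $\|JSZ\|_F\lesssim\sqrt n$. Sum \eqref{test} over the columns $v$ of $Z$, using $\|z\|\le2\|v\circ\psi\|$. This gives
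\[
\gap\lesssim\sum_i(1+|\lambda_i|)\psi_i^2\|Z_i\|+\sum_i|\bar\lambda_i|\psi_i^2+\|\psi\|\,\|\Diag(\psi)Z\|_F.
\]
From $J\Lambda\psi=-JH\psi$ and $\|\lambda\|\lesssim\sqrt n$ we get $\|\Lambda\psi\|\lesssim\|\psi\|$. Apply the Cauchy--Schwarz inequality to the first sum and \eqref{dom} to the second.
\end{proof}

\subsection{A sharp test direction}
The constant $r_*$ requires the cheapest correction that makes $va^\top$ tangent. This correction is built from the resolvent. The eigenvalue comparison at the end of the proof is similar to those used for overparameterized factorizations in \cite{Zha}.

\begin{lem}\label{sharp}
We have $\gap=o(n\delta)$.
\end{lem}
\begin{proof}
Fix $\eps_1\in(0,\eps/4)$ and put $j=\lfloor\eps_1p\rfloor$. Let $a_1,\dots,a_j$ be orthonormal eigenvectors of $R^\top R/n$ for its $j$ smallest eigenvalues, and let $\theta$ be the mean of these eigenvalues. Put $\Psi=R[a_1,\dots,a_j]$. Since $\Psi\Psi^\top\preceq X$, averaging Lemma~\ref{mult} over $a_1,\dots,a_j$ gives $\gap\lesssim n\theta+\gap/j$. The constant does not depend on $\eps_1$. It therefore suffices to prove $\theta\le13(\eps_1/\eps)\delta$. Assume the contrary.

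Let $Q$ project onto the leading $r-j$ eigenvectors of $\rho$. With $R_0$ from Proposition~\ref{trial}, put $Z=(I-Q)R_0$. Then $Z=R_0-RB_0$ with $\|B_0\|_2\le\|R_0\|_2/\sqrt{n\theta}\lesssim1$. Also $\|\Psi\|_2^2\le n/(r-j)$. So $\sqrt pZ$ and $\sqrt p\Psi$ are admissible through (b). For $\Xi=(ZZ^\top)\circ(\Psi\Psi^\top)/j$, Lemma~\ref{four} gives
\begin{equation}\label{xi}
\|\Xi\|_F\le|ZZ^\top|_4\,|\Psi\Psi^\top|_4/j\lesssim n^{-1/32}\sqrt{n\delta}.
\end{equation}
Corollary~\ref{huber}, applied to a constant multiple of $\sqrt p\Psi$, gives $\|\diag(\Psi\Psi^\top)-j\theta e\|_1\lesssim n\sqrt\delta$. The rows of $Z$ are bounded, so
\[
\Tr\Xi=\theta\|Z\|_F^2+o(n\delta)=O(n\delta).
\]

\noindent{\bf Step 1.} We prove that $-\ip S{ZZ^\top}\le\Tr\Xi+o(n\delta)$.

Fix $\kappa\in(0,1)$, and put $B=JG_\kappa$ and $T=(I-\rho)^{-1}(I-B\circ X)$. Let $v$ be a column of $Z$. Draw $a$ uniformly from the unit sphere in the span of $a_1,\dots,a_j$. Put $\psi=Ra$, $z=v\circ\psi$ and
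\[
V=va^\top-\Delta,\qquad\Delta=B\Diag(z)R+J\Diag(Tz)R.
\]
Then $\diag(VR^\top)=z-(B\circ X)z-(I-\rho)Tz=0$, so $V$ is allowed in \eqref{sosp}. Write $\mathbf A$ for the operation that averages over $a$ and sums over $v$. Thus $\mathbf A\,zz^\top=\Xi$.

We first bound the cross term. Since $X$ is positive semidefinite with unit diagonal, $\|B\circ X\|_2\le\|B\|_2$. So $\|T\|_2\lesssim1$ and $\|\Delta a\|\lesssim\|\psi\|_\infty^2\|v\|$. Moreover $\E\|\psi\|_\infty^4\lesssim(\delta\log n)^2$ and $\|JSZ\|_F=\|J(H+\Lambda)R_0\|_F\lesssim\sqrt{n\delta}$. Hence $\mathbf A|v^\top S\Delta a|=o(n\delta)$, and \eqref{sosp} gives
\[
-\ip S{ZZ^\top}\le\mathbf A\ip{H_\kappa+\Lambda}{\Delta\Delta^\top}+o(n\delta).
\]
We have
\[
\mathbf A\,\Delta\Delta^\top\preceq2B(\Xi\circ X)B^\top+2J\big((T\Xi T^\top)\circ X\big)J .
\]
So the contribution of $\Lambda$ is $O(\|\lambda\|\|\Xi\|_F)=o(n\delta)$.

By \eqref{law}, both $B$ and $B^\top H_\kappa B$ equal $m_\kappa I$ up to entrywise errors $O_\prec(n^{-1/2})$. For the second matrix, note that it equals $G_\kappa-xx'^\top-x'x^\top$, where $x=G_\kappa e/\sqrt n$ and $\|x'\|\lesssim1$. By \eqref{apriori}, the entrywise products of both matrices with $X$ are within Frobenius distance $O_\prec(\sqrt{n\delta})$ of $m_\kappa I$. Together with \eqref{xi}, this gives
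\begin{align*}
\mathbf A\|H_\kappa^{1/2}B\Diag(z)R\|_F^2&=\ip{(B^\top H_\kappa B)\circ X}\Xi=m_\kappa\Tr\Xi+o(n\delta),\\
\mathbf A\|Tz\|^2&\le8(1-m_\kappa)^2\Tr\Xi+o(n\delta).
\end{align*}
By the triangle inequality, $\mathbf A\ip{H_\kappa}{\Delta\Delta^\top}\le(1+O(\sqrt\kappa))\Tr\Xi+o(n\delta)$, with an absolute implied constant. Since $\kappa$ is arbitrary, the claim follows.

\medskip\noindent{\bf Step 2.} We have $-\ip S{ZZ^\top}=-\ip S{R_0R_0^\top}=\gap-o(n\delta)$. Theorem~\ref{primal} gives $\|Z\|_F^2=n\ip{I-Q}{\rho_*}+o(n)$. So Step 1 and \eqref{close} yield
\[
\|\rho-\rho_*\|_F^2\le2\theta\ip{I-Q}{\rho_*}+o(\delta).
\]
Since $\ip{\rho-Q\rho Q}{\rho_*}\le3j\theta\delta\le3\eps_1\theta$, we get
\[
\|\rho\|_F^2+\|\rho_*\|_F^2-2\ip{Q\rho Q+\theta(I-Q)}{\rho_*}\le6\eps_1\theta+o(\delta).
\]
Let $r'=\rank\rho_*$. By \eqref{star}, $r-j-r'\ge\eps p/2$. The leading $r'$ eigenvalues of $Q\rho Q+\theta(I-Q)$ are $\theta_1,\dots,\theta_{r'}$. By von Neumann's inequality, the left side of the last display is at least $\sum_{i>r'}\theta_i^2\ge\eps p\theta^2/2$. This contradicts $\theta>13(\eps_1/\eps)\delta$.
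\end{proof}

\subsection{Exact optimality}
\begin{theo}\label{exact}
Whp, every $R$ satisfying \eqref{sosp} with $r\ge(1+\eps)r_*$ has $\gap=0$.
\end{theo}
\begin{proof}
Lemma~\ref{sharp} and Theorem~\ref{primal} give $\|X-\bar X\|_*=o(n)$. By the Powers--St{\o}rmer inequality, $Z=\bar X^{1/2}-X^{1/2}$ satisfies $\|Z\|_F^2\le\|X-\bar X\|_*=o(n)$. Thus all but $o(n)$ rows of $Z$ have norm $o(1)$. Lemma~\ref{deloc} and \eqref{dom} show that, for $\psi\in\V$,
\[
\|\Diag(\psi)Z\|_F^2\lesssim\psi^\top\bar S\psi+o(1)\|\psi\|^2 .
\]
Lemma~\ref{mult} therefore becomes
\begin{equation}\label{last}
\gap\lesssim o(1)\|\psi\|^2+\|\psi\|(\psi^\top\bar S\psi)^{1/2}+\psi^\top\bar S\psi\qquad(\psi=Ra,\ \|a\|=1).
\end{equation}

Put $j=\lfloor\eps r_*/2\rfloor$. If $\theta_{r-j}=0$, take $\psi=0$. Otherwise, Theorem~\ref{dual} shows that the $r-j$ smallest eigenvalues of $\bar S$ on $\V$ have sum at least some $c(\eps)>0$. Hence
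\[
\gap=\ip{\bar S}X\ge c(\eps)\,n\theta_{r-j}.
\]
Among the last $j$ eigenvectors $a$ of $R^\top R$, one has $\psi^\top\bar S\psi\le\gap/j$. It also has $\|\psi\|^2\le n\theta_{r-j}\lesssim\gap$. Now \eqref{last} reads $\gap\le o(1)\,\gap$, so $\gap=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{equi}]
The lower bound in (i) is in Theorem~\ref{primal}. The upper bound follows from Theorem~\ref{dual} and $\bar S\bar X=0$. Part (ii) is Theorem~\ref{exact}. Part (iii) follows from Theorem~\ref{primal}, \eqref{star} and \eqref{value}.

Every optimal solution of \eqref{BIS} has $\|\bar X\|_2\le n\|\rho_*\|_2+o(n\sqrt\delta)=o(n^{4/5})$. It is therefore feasible for the equipartition SDP when $k\le n^{1/5}$, which proves the corollary.
\end{proof}

\section{Conclusion}\label{s6}
For almost every graph, the Burer--Monteiro factorization of the bisection and max-cut SDPs has a sharp threshold at $0.932\ldots n^{2/5}$ columns. Below the threshold it cannot represent an optimal solution. Above the threshold all its second order stationary points are optimal. No perturbation of the cost and no regularity assumption is needed.

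Our proof uses the edge probability $\frac12$ in Lemma~\ref{lind}, where the entries must be symmetric. Other densities, and sparse graphs in particular, remain open. So do the window $r=(1+o(1))r_*$ and the number of iterations that a local algorithm needs at this rank.

\appendix
\section{Useful auxiliary results}
\subsection{The diagonal mapping on a random subspace}
\begin{lem}\label{haar}
Let $\mathcal X\subset\R^n$ be a uniformly random subspace of dimension $O(p)$, let $\eps\in(0,\frac1{10})$, and let $n$ be large. Below, $\Theta$ ranges over all symmetric matrices with range in $\mathcal X$.
\begin{itemize}
\item[(i)] There are $M_0\ge1$ and $\alpha>0$, depending only on $\eps$, such that with probability at least $1-e^{-\alpha n}$,
\[
[\Theta]_{M_0}\ge(\sqrt2-\eps)\|\Theta\|_F .
\]
\item[(ii)] For $M\ge1$ and $x>0$, with probability at least $1-(4/\eps)^ne^{-xn}$,
\[
[\Theta]_M\le(1+4\eps)\big(2\sqrt x\|\Theta\|_F+2xM\|\Theta\|_2\big).
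\]
\end{itemize}
\end{lem}
\begin{proof}
Realize $\mathcal X$ as the range of a standard Gaussian matrix $\Gamma$. The range is independent of $\Gamma^\top\Gamma$. At the cost of a factor $2$ in the failure probability, we may therefore restrict to the event $\|\Gamma^\top\Gamma-nI\|_2=o(n)$. On this event the spectral and Frobenius norms of $\Theta=\Gamma B\Gamma^\top$ are $(1+o(1))n$ times those of $B$. The variables $\xi_i=\Gamma_i^\top B\Gamma_i-\Tr B$ are independent, and $d^\top\diag(\Theta)=d^\top\xi$ for $d\perp e$.

(i) Fix $B$ with $\|B\|_F=1$. The $\xi_i$ are centered and uniformly subexponential, with variance $2$. Let $u$ be $\xi$ clipped to $[-t,t]$. Given $\eps'>0$, choose $t\ge1$ so that $\E u_i^2\ge2-\eps'/2$. By Bernstein's inequality, outside an event of probability $e^{-cn}$,
\[
\big|\|u\|^2-2n\big|\le\eps'n,\qquad t|e^\top\xi|\le\eps'n .
\]
Then $d=Ju/\sqrt{2+\eps'}$ is allowed with $M_0=2t$, and $d^\top\xi\ge(2-2\eps')n/\sqrt{2+\eps'}$. Take a union bound over an $n^{-2}$-net of matrices $B$, which has size $e^{O(p^2\log n)}=e^{o(n)}$. The estimate $[\Gamma B\Gamma^\top]_{M_0}\le2n^{3/2}\|B\|_F$ extends the bound to all $B$.

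(ii) For a standard Gaussian $g$ and $|s|<\frac12$, we have $\log\E e^{s(g^2-1)}\le s^2/(1-2|s|)$. So for fixed $d$ and $B$, Chernoff's bound gives
\[
d^\top\xi\le n\big(2\sqrt x\|B\|_F+2xM\|B\|_2\big)
\]
except with probability $e^{-xn}$. The allowed vectors $d$ form a symmetric convex body. It has an $\eps$-net in its own norm of size at most $(3/\eps)^n$. The right side above is a norm of $B$, whose unit ball has an $\eps$-net of size $e^{o(n)}$. Passing from the two nets to all $d$ and $B$ costs a factor $(1-\eps)^{-2}$.
\end{proof}

\subsection{Restoring the sum of the rows}
\begin{lem}\label{repair}
Suppose $Y$ has unit rows, $\|Y\|_2^2\le n/4$ and $\|Y^\top e-v\|\le n/10$. Then there is $\widehat Y$ with unit rows such that $\widehat Y^\top e=v$ and $\|\widehat Y_i-Y_i\|\le2\|Y^\top e-v\|/n$ for all $i$.
\end{lem}
\begin{proof}
Put $x=Y^\top e-v$ and run the flow $\dot Y_i=-(I-Y_iY_i^\top)x$. It preserves unit rows and satisfies $\dot x=-(nI-Y^\top Y)x$. As long as $\|Y\|_2^2\le n/2$, we have $\|x(t)\|\le e^{-nt/2}\|x(0)\|$. During that time each row moves by at most $2\|x(0)\|/n\le\frac15$, so $\|Y\|_2\le0.7\sqrt n$. Hence the condition holds for all time. Let $\widehat Y$ be the limit of the flow.
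\end{proof}

\subsection{Low-energy vectors are spread out}
\begin{lem}\label{deloc}
For each $\tau>0$ there is $\tau'>0$ such that, whp, $\sum_{i\in T}\psi_i^2\le8\psi^\top H_\tau\psi$ for all $\psi$ and all sets $T$ with $|T|\le\tau'n$.
\end{lem}
\begin{proof}
Fix a unit vector $x$. By \eqref{law}, $x^\top Gx\le2$ whp, and then $\lambda_{\max}(W+xx^\top/2)\le2+\delta$. This eigenvalue is a convex and $O(n^{-1/2})$-Lipschitz function of the signs. Hence $xx^\top\preceq2H_\tau$ except with probability $4e^{-c\tau^2n}$. For small $\tau'$ we can take a union bound over all $T$ and over a $\frac12$-net of the unit vectors supported on $T$.
\end{proof}

\section{Proof of Proposition~\ref{trial}}\label{appB}
As in \cite{MS,BN}, we start from a function of $W$ concentrated near the spectral edge. Normalizing its rows directly would lose a constant factor in the correction term, so we first flatten its diagonal with a resolvent.

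Fix small $\eps,\kappa>0$. There is a nonnegative function $\phi(t)=\sum_lc_l/(t+s_l)$ on $[-\frac12,\infty)$, with finitely many $s_l\in[1,2]$, such that
\[
|\phi(t)-(\mu/\delta-t)_+|\le\eps(1+t)^{-3}.
\]
To see this, approximate $(1+t)^3(\mu/\delta-t)_++\eps/2$ by a polynomial in $1/(1+t)$, multiply by $(1+t)^{-3}$, and separate the repeated poles. The decay at infinity forces $\sum_lc_l=0$.

Write $F_l=G_{s_l\delta}$, and define
\[
\Theta=n\delta\,\phi(H/\delta)=\delta^{-1/2}\sum_lc_lF_l,\qquad\tau=\Tr(\Theta)/n,\qquad x=\diag(\Theta)-\tau e.
\]
By \eqref{law} and \eqref{sums}, we have $\|x\|_\infty\prec\sqrt\delta$, $\|\Theta\|_2\lesssim n\delta$, $\tau=1+O(\eps)$ and
\begin{equation}\label{theta}
\ip H\Theta+\|\Theta\|_F^2/(2n)=n\nu_*+O(\eps)n\delta .
\end{equation}
A superscript $(i)$ or $(ij)$ will indicate that the listed vertices are deleted from $W$. We write $w$ for the remaining part of column $i$. For a resolvent $F=(zI-W)^{-1}$ and $j,j'\ne i$, the Schur complement formulas read
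\begin{equation}\label{schur}
F_{ii}=\frac1{z-W_{ii}-w^\top F^{(i)}w},\qquad F_{ji}=F_{ii}(F^{(i)}w)_j,\qquad F_{jj'}=F^{(i)}_{jj'}+\frac{F_{ji}F_{ij'}}{F_{ii}}.
\end{equation}

\noindent{\bf Step 1.} Whp, $\|x\|^2\le(2+o(1))\|\Theta\|_F^2/n$.

Put $\omega_l=(2+s_l\delta-\Tr(F_l)/n)^{-1}=1+O_\prec(\sqrt\delta)$ and $t_i=\Theta_{ii}-\delta^{-1/2}\sum_lc_l\omega_l$. Then $\|x\|^2\le\sum_it_i^2$. For any $j\ne i$, expanding \eqref{schur} with \eqref{law} and \eqref{quad} gives
\[
(F_l)_{ii}=\omega_l+w^\top F_l^{(ij)}w-\Tr(F_l^{(ij)})/n+O_\prec(n^{-1/2}).
\]
Hence
\[
t_i=w^\top\Theta^{(ij)}w-\Tr(\Theta^{(ij)})/n+O_\prec(\delta^{3/4}).
\]
Given $W^{(ij)}$, the main terms of $t_i$ and $t_j$ are independent and centered. Each has variance $2n^{-2}\sum_{k\ne k'}(\Theta^{(ij)}_{kk'})^2$. Outside an event of superpolynomially small probability, this equals $(v+o(1))\delta$, where $v=\frac2\pi\int_0^\infty\phi(t)^2\sqrt t\,dt$.

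Truncate the $t_i$ at $n^{1/100}\sqrt\delta$, which whp changes none of them. Then $\E t_i^2=(v+o(1))\delta$ and $\E t_i^2t_j^2=(v^2+o(1))\delta^2$. Chebyshev's inequality and \eqref{sums} prove the claim.

\medskip\noindent{\bf Step 2.} Fix $i$, and put $\xi_j=(G_\kappa)_{ij}x_j$ for $j\ne i$ and $\xi_i=0$. Then
\begin{equation}\label{off}
\xi^\top\Theta e_i\prec\delta^{3/4},\qquad\xi^\top\Theta\xi\prec\delta^{1/2}.
\end{equation}
Let $x'$ be the centered diagonal of $\Theta^{(i)}$. By \eqref{schur}, $x_j-x_j'\prec\delta^{3/2}$. So $\xi=(G_\kappa)_{ii}\Diag(x')G_\kappa^{(i)}w+\xi'$ with $\|\xi'\|\prec\delta^{3/2}$.

The identity $G_\kappa F_l=(F_l-G_\kappa)/(\kappa-s_l\delta)$ and \eqref{law} show that the diagonal of $G_\kappa F_l$ is constant up to $O_\prec(\delta)$. The same holds after deleting $i$. Since $x'$ is centered and $\|F_l^{(i)}\|_F\prec n\delta$, \eqref{quad} gives
\[
w^\top F_l^{(i)}\Diag(x')G_\kappa^{(i)}w\prec\delta^{3/2},\qquad\|F_l^{(i)}w\|\prec\delta^{-1/4},\qquad\xi^\top F_l^{(i)}\xi\prec\delta .
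\]
By \eqref{schur}, $\xi^\top F_le_i\prec\delta^{5/4}$ and $\xi^\top F_l\xi\prec\delta$. Summing over $l$ proves \eqref{off}.

\medskip\noindent{\bf Step 3.} Put $D=\Diag(x)$ and $Y=(I-\frac12G_\kappa D)\Theta^{1/2}$. Then
\[
\diag(YY^\top)=\tau e+x-(G_\kappa\circ\Theta)x+y/4,\qquad y=\diag(G_\kappa D\Theta DG_\kappa).
\]
By \eqref{off}, $\|(G_\kappa\circ\Theta)x-m_\kappa\tau x\|=o(\sqrt{n\delta})$ and $\|y\|_\infty\prec\sqrt\delta$. Also $\|y\|_1\lesssim n\delta$. Hence, with an absolute constant,
\begin{equation}\label{resid}
\|\diag(YY^\top)-\tau e\|\lesssim(\eps+\sqrt\kappa)\sqrt{n\delta}.
\end{equation}
Since $G_\kappa HG_\kappa\preceq G_\kappa$,
\[
\ip H{YY^\top}\le\ip H\Theta-x^\top\diag(\Theta HG_\kappa)+\tfrac14x^\top(G_\kappa\circ\Theta)x.
\]
From $\sum_lc_l=0$ we get $\Theta HG_\kappa=-\delta^{1/2}\sum_lc_ls_lF_lG_\kappa$. As $x$ is centered, the middle term is $O_\prec(n\delta^2)$. Step 1 and \eqref{theta} now give $\ip H{YY^\top}\le n\nu_*+O(\eps)n\delta$.

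It remains to enforce the constraints. We have $\|G_\kappa D\|_2\prec\sqrt\delta$. So $\|Y\|_2^2\lesssim n\delta$, and \eqref{law} gives $\|Y^\top e\|^2/n\prec\delta^{-1/2}$. Normalize the rows of $Y/\sqrt\tau$, replacing any zero row by a unit vector. Then apply Lemma~\ref{repair} with target sum zero. By \eqref{resid}, the resulting matrix $R_0$ satisfies
\[
\|R_0-Y/\sqrt\tau\|_F\lesssim(\eps+\sqrt\kappa)\sqrt{n\delta}.
\]
Thus $\|R_0\|_2^2\lesssim n\delta$. The triangle inequality for $\En^{1/2}$ gives $\nu(R_0R_0^\top)\le\nu_*+O(\eps+\sqrt\kappa)\delta$. These constants are absolute, and $\eps,\kappa$ are arbitrary. \qed

\end{document}
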